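\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Small-scale concentration in polyhedra]{Small-scale eigenfunction concentration and control in arbitrary polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
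Let $P\subset\RR^n$ be a bounded polyhedron, not necessarily convex. We prove that every normalised Dirichlet or Neumann eigenfunction with eigenvalue at least $C\ep^{-N}$ has mass at least $C^{-1}\ep^N$ within distance $\ep$ of the edges, where $N$ depends only on $n$. For polygons the high energy bound is $c\,\ep^4/\log(1/\ep)$, and the exponent $4$ is optimal. We also prove that the Schr\"odinger equation is observable from any neighbourhood of the edges in any positive time. The main dynamical ingredient is that trajectories staying $\ep$-away from the edges have periodic itineraries, with period bounded by a power of $1/\ep$.
\end{abstract}
\maketitle

\section{Introduction}

This paper treats a dynamical and a spectral question about a polyhedron. For how long can a billiard trajectory avoid the edges before it starts repeating itself? And how little of its mass can an eigenfunction place near the edges?

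By a \emph{polyhedron} we mean a connected open set $P\subset\RR^n$, $n\ge2$, which is the interior of a finite union of closed $n$-simplices. Its \emph{singular set} $\cS$ consists of the boundary points near which $P$ does not coincide with a half-space. We write $U_\ep=\{x\in P:\dist(x,\cS)<\ep\}$, and $\Delta$ is either the Dirichlet or the Neumann Laplacian.

On the dynamical side, Galperin, Kr\"uger and Troubetzkoy \cite{GKT} showed that in a polygon or a convex polyhedron, a trajectory which never enters $U_\ep$ hits the faces in a periodic order. Such trajectories fill finitely many tubes \cite{HHM,CGM}. These results give no upper bound for the periods in terms of $\ep$. For triangles, an effective form of the argument of \cite{GKT} is due to Scheglov \cite{S}.

On the spectral side, Hassell, Hillairet and Marzuola \cite{HHM} proved that all normalised eigenfunctions of a polygon satisfy
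\begin{equation}\label{eq:old}
\int_{U_\ep}|u|^2\ge c(\ep)>0 .
\end{equation}
Ceki\'c, Georgiev and Mukherjee \cite{CGM} extended \eqref{eq:old} to convex polyhedra. They asked whether their dynamical results survive without convexity, and how $c(\ep)$ depends on $\ep$. Recently Qu and Duan \cite{QD} obtained, for convex $P$ with Dirichlet conditions, a resolvent estimate and Schr\"odinger observability from $U_\ep$ in sufficiently large time. All three papers argue by contradiction with semiclassical measures, so their constants are not quantified. Quantitative observability from small sets has been studied on flat tori; see \cite{LY}.

Our main result removes convexity and quantifies \eqref{eq:old}, with no arithmetic assumption on $P$.

\begin{theorem}\label{thm:main}
There is $N=N(n)$ such that for every polyhedron $P\subset\RR^n$ there is $C>0$ with the following property. If $0<\ep\le\frac12$, $-\Delta u=\lambda u$ and $\|u\|_{L^2(P)}=1$, then
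\begin{align}
\int_{U_\ep}|u|^2&\ge C^{-1}\ep^{N}&&\text{if }\lambda\ge C\ep^{-N},\label{eq:high}\\
\int_{U_\ep}|u|^2&\ge \exp(-C\ep^{-N})&&\text{for every }\lambda.\label{eq:all}
\end{align}
\end{theorem}

Thus \eqref{eq:high} holds for every eigenfunction on neighbourhoods shrinking like $\lambda^{-1/N}$. The condition on $\lambda$ cannot be dropped. Indeed, the square has eigenspaces of arbitrarily large dimension, spanned by trigonometric polynomials, so it has eigenfunctions vanishing to any prescribed order at all four corners.

In the plane we find the best exponent.

\begin{theorem}\label{thm:plane}
For every polygon $P$ there is $c>0$ such that, for $0<\ep\le\frac12$ and any sequence of normalised eigenfunctions $u_j$ with eigenvalues tending to infinity,
\[
\liminf_{j\to\infty}\int_{U_\ep}|u_j|^2\ge\frac{c\,\ep^4}{\log(1/\ep)} .
\]
\end{theorem}

The eigenfunctions $\frac2\pi\sin x_1\sin jx_2$ of $(0,\pi)^2$ have mass $O(\ep^4)$ in $U_\ep$, so only the logarithm could be improved. The bound \eqref{eq:high} comes from a time-dependent estimate.

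\begin{theorem}\label{thm:obs}
There is $N=N(n)$ such that for every polyhedron $P\subset\RR^n$ and every $T>0$ there is $C>0$ with
\begin{equation}\label{eq:weak}
\|u_0\|_{L^2(P)}\le C\ep^{-N}\Big(\|e^{it\Delta}u_0\|_{L^2((0,T)\times U_\ep)}+\|(1-\Delta)^{-1}u_0\|_{L^2(P)}\Big)
\end{equation}
for all $u_0\in L^2(P)$ and $0<\ep\le\frac12$. Moreover, for all $\ep,T>0$,
\begin{equation}\label{eq:obs}
\|u_0\|_{L^2(P)}\le C(P,\ep,T)\,\|e^{it\Delta}u_0\|_{L^2((0,T)\times U_\ep)}.
\end{equation}
\end{theorem}

\subsection{An outline of the argument}
Call a trajectory \emph{$\ep$-free} if it avoids $U_\ep$. We show that the initial conditions which stay $\ep$-free for time $L$ have volume at most $C\ep^{-N}L^{1-n}$, and that long $\ep$-free trajectories have itineraries of period at most $C\ep^{-N}$ away from their ends (Theorem \ref{thm:dyn}). We start from the observation of \cite{GKT} that a tube crossed by another at a small angle can be widened. The new step is to apply it to all elliptic tubes at once, weighted by a high power of their cross-section. Two crossing tubes of the same shape contain a shorter tube whose cross-section is larger by a fixed factor, and this gives a recursion in the length which needs no convexity. Periodicity then follows by an argument of Morse--Hedlund type \cite{MH,FW}.

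On the analytic side we replace semiclassical measures by a wave packet transform, in the spirit of \cite{CF}. Packets which come near $\cS$ do so with polynomial frequency and are observed there. The other packets are cut off, as in the method of Burq and Zworski \cite{BZ} used in \cite{HHM,CGM}. Because $\ep$ may depend on the energy, they may lie in slowly bending or twisting corridors instead of exactly periodic tubes. We handle this with a Galilean invariant uncertainty principle.

For polygons we sharpen the volume bound using the raising and lowering operators of Guillemin and Kazhdan \cite{GK}. These were used to study invariant functions on flat cone surfaces by Forni and Moll \cite{FM}, and on triangles in \cite{O}.

\subsection{Open questions}
Our exponent $N(n)$ is computable but large, and we do not determine its best value for $n\ge3$. We also do not know whether the logarithm in Theorem \ref{thm:plane} is needed.

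\subsection{Structure of the paper}
Section \ref{sec:prelim} collects elementary facts. Sections \ref{sec:dyn} and \ref{sec:quant} contain the dynamical results, and Section \ref{sec:control} the control estimates. The three theorems are proved in Section \ref{sec:proof}, using a low energy bound from Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

We rescale so that $\diam P=1$, put $d=n-1$, and write points of $\RR^n$ as $b=(y,z)\in\RR^d\times\RR$. Constants $C,c>0$ may depend on $P$ and on the observation time $T$, while $C_n$ and $N$ depend only on $n$. All may change from line to line. By monotonicity in $\ep$, it suffices to prove the theorems for $\ep\le c$.

\subsection{The double}
Let $M$ be the double of $\overline P\setminus\cS$ along $\pa P\setminus\cS$. It is an incomplete, flat, oriented manifold of finite volume, with a projection $\pi:M\to\overline P$ sending geodesics to billiard trajectories. Eigenfunctions extend smoothly to $M$ by odd or even reflection. The function $\rho(x)=\dist(\pi x,\cS)$ is $1$-Lipschitz, and $\{\rho\ge r\}$ is compact for $r>0$. We also write $U_r$ for $\{\rho<r\}\subset M$.

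A geodesic segment is \emph{$\ep$-free} if $\rho\ge\ep$ on it. The exponential map at any of its points is then defined, and is a local isometry, on the open $\ep$-neighbourhood of the corresponding Euclidean segment. Label the finitely many hyperplanes spanned by faces of $P$, and let $\sigma_w$ be the reflection in the hyperplane $w$. The \emph{word} of a segment transversal to $\pa P$ is the sequence of labels at its crossings of $\pa P$.

\begin{lemma}\label{lem:basic}
There is $c_0\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(a)] $\exp_x$ is injective on $B(0,c_0\rho(x))$, and a geodesic through $x$ crosses $\pa P$ transversally at most once within time $c_0\rho(x)$ of $x$.
\item[(b)] An $\ep$-free segment of length at least $2$ meets $\pa P$ at angles at least $\ep$. Its crossings are at least $c_0\ep$ apart, and there is one in every closed interval of length $1$.
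\item[(c)] $\exp_x$ is not defined on any closed two-dimensional unit disc centred at $0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The ball $B=B(\pi x,\rho(x))\subset\RR^n$ misses $\cS$. By connectedness, $\pa P\cap B$ is therefore a union of disjoint full hyperplane sections of $B$. If $c_0$ is small, two hyperplanes from our finite list which both meet $B(\pi x,2c_0\rho(x))$ are not parallel and intersect inside $B$. So $P$ fills either all of this smaller ball or one side of a single hyperplane in it, which gives (a).

(b) A geodesic without crossings, or one tangent to a face, projects to a straight segment of $\overline P$ and has length at most $1$. If a crossing angle were less than $\ep$, a geodesic tangent to that face would stay in the $\ep$-neighbourhood of our segment for a time greater than $1$. The spacing follows from (a).

(c) Otherwise, after a small perturbation, we may assume $\pi x\in P$. Each ray from $\pi x$ in the plane of the disc first meets $\pa P$ outside $\cS$, and transversally. The label of this point is locally constant on the circle of rays, hence constant. But two opposite rays cannot cross the same hyperplane.
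\end{proof}

\subsection{Frames}
A \emph{frame} at $x$ is a linear isomorphism $f:\RR^n\to T_xM$. Let $\Dom f$ be the open set of $b$ for which $\exp_x(fb)$ is defined, and let $f\cdot b$ be the parallel transport of $f$ to that point. Functions on $M$ are evaluated at the base point of a frame. By flatness, $(f\cdot b)\cdot(b'-b)=f\cdot b'$ whenever $[b,b']\subset\Dom f$. For fixed $b$ the \emph{translation} $f\mapsto f\cdot b$ is injective, and in suitable Euclidean charts it reads $(x,f)\mapsto(x+fb,f)$.

Let $\cF$ be the bundle of oriented orthonormal frames. Translations preserve its natural measure and are generated by commuting vector fields $X_1,\dots,X_n$. We use the open sets
\[
\cO(r,\ell)=\{f\in\cF:\ f\cdot ze_n\text{ is defined and }\rho(f\cdot ze_n)>r\text{ for }|z|\le\ell\}.
\]
Let $\psi\ge0$ be a fixed bump function, rescaled to have compact support in $\{|y|<r,\ |z|<\ell\}$ and integral $1$. The \emph{$(r,\ell)$-smoothing} of a set $\cK\subset\cO(3r,3\ell)$ is $\chi=\int\psi(b)\mathbf 1_{\cK\cdot b}\,db$. This is a convolution in the directions $X_j$, so for $\alpha=(\alpha',\alpha_n)$,
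\begin{equation}\label{eq:smooth}
X^\alpha\chi=\int\pa^\alpha\psi(b)\,\mathbf 1_{\cK\cdot b}\,db,\qquad \|\pa^\alpha\psi\|_{L^1}\le C_\alpha r^{-|\alpha'|}\ell^{-\alpha_n}.
\end{equation}

\subsection{An uncertainty principle}
The next lemma is a form of a classical fact; compare \cite{AB}.

\begin{lemma}\label{lem:up}
Let $B_0,B_1\subset\RR^d$ be balls of radius $R$. Let $v$ be smooth and compactly supported on $[0,T]\times\RR^n$, with $v(0)$ supported in $B_0\times\RR$ and $v(T)$ in $B_1\times\RR$. Then
\[
\|v(0)\|_{L^2}^2\le C(n,R,T)\int_0^T\|(i\pa_t+\Delta)v\|_{L^2}^2\,dt .
\]
\end{lemma}

\begin{proof}
The operator $\mathbf 1_{B_1}e^{iT\Delta_y}\mathbf 1_{B_0}$ on $L^2(\RR^d)$ has kernel a constant times $e^{i|y-y'|^2/4T}$ on $B_1\times B_0$. Moving the balls multiplies the kernel by unimodular functions of $y$ and of $y'$, so the norm $\gamma$ does not depend on the centres. The operator is compact, so $\gamma$ is attained. A nonzero function and its Fourier transform cannot both have compact support, hence $\gamma<1$. The unitary $e^{iT\pa_z^2}$ commutes with the cut-offs. Therefore the norm of $e^{iT\Delta}v(0)$ outside $B_1\times\RR$ is at least $(1-\gamma^2)^{1/2}\|v(0)\|$. By Duhamel's formula it is at most $\int_0^T\|(i\pa_t+\Delta)v\|\,dt$.
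\end{proof}

\section{Billiard dynamics on arbitrary polyhedra}\label{sec:dyn}

Let $E(\ep,L)$ be the set of unit tangent vectors whose geodesic is $\ep$-free on $[0,L]$, and let $|E(\ep,L)|$ be its Liouville measure. We first bound it with a loss of $L^{1/2}$.

\begin{prop}\label{prop:vol}
For all $L>0$ we have $|E(\ep,L)|\le C\ep^{-N}L^{1/2-d}$.
\end{prop}

\begin{proof}
\emph{Step 1: a measure on tubes.} Write a general frame as $f(y,z)=Ay+zv$. Let $B\subset\RR^d$ be the closed unit ball, and put
\[
\cT_L=\{f:\ B\times[-L,L]\subset\Dom f\}.
\]
For an exponent $\kappa\ge2$ chosen below, set $q=n\kappa+n^2+1$ and
\[
d\nu=|\det f|^\kappa\,|v|^{-q}\,\mathbf 1_{\{\dist(v,A\RR^d)\ge1\}}\,dx\,dA\,dv .
\]
From now on we consider only frames with $\dist(v,A\RR^d)\ge1$. If $f\in\cT_1$ and $|y|=1$, the parallelogram $\{sAy+tv:|s|,|t|\le1\}$ contains the centred disc of radius $\min(|Ay|/|v|,1)$. Lemma \ref{lem:basic}(c) gives
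\begin{equation}\label{eq:Av}
\|A\|\le|v|\quad\text{on }\cT_1 .
\end{equation}
Hence $\nu(\cT_1)\le C\int_{|v|\ge1}|v|^{n\kappa+nd-q}\,dv<\infty$.

We use three operations on frames. Translations preserve $\nu$. The \emph{dilation} $A\mapsto AG$, with $G\in GL_d(\RR)$, multiplies $\nu$ by $|\det G|^{\kappa+n}$. The \emph{shears} $S_\eta:v\mapsto v+A\eta$ form an action of $\RR^d$ which preserves $|v|^q\,d\nu$. By \eqref{eq:Av},
\begin{equation}\label{eq:shear}
\nu(S_\eta Y)\ge\tfrac12\nu(Y)\qquad\text{for }Y\subset\cT_1,\ |\eta|\le1/(4q).
\end{equation}

\emph{Step 2: two balls contain a larger ellipsoid.} Let $a=1/(4d)$. For $|y_1|\le2$ we have $(|y_1|-a)^2\le(1-a)y_1^2+a^2$. So the union of the open unit balls centred at $\pm ae_1$ contains the ellipsoid
\[
(1-a)y_1^2+y_2^2+\dots+y_d^2<1-a^2 .
\]
Its volume exceeds that of $B$, since $(1-a^2)^d>1-a$. Shrinking it slightly, we find $\beta,\delta\in(0,\frac14)$ depending only on $n$, and for each unit vector $e$ a map $G_e$ of determinant $1+\delta$, such that
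\begin{equation}\label{eq:ellipsoid}
ae+G_eB\subset B\cup(y+B)\qquad\text{whenever }|y-2ae|\le3\beta .
\end{equation}

\emph{Step 3: crossed tubes.} Let $K\ge4$ and $L'=L/K$. Call $f\in\cT_L$ \emph{crossed} if $S_\eta f\in\cT_L$ for some $\eta$ with $1/L<|\eta|<\beta/L'$. In that case $\Dom f$ contains $(B\cup(z\eta+B))\times\{z\}$ for $|z|\le L$. Put $z_0=2a/|\eta|\le L/2$. Choose $z_1\in L'\ZZ$ with $0\le z_0-z_1<L'$, and choose $e$ within $\beta$ of $\eta/|\eta|$ from a fixed finite net of the sphere. For $|z-z_1|\le L'$ we have $|z|\le L$ and $|z\eta-2ae|\le3\beta$. By \eqref{eq:ellipsoid}, the dilation of $f\cdot(ae,z_1)$ by $G_e$ belongs to $\cT_{L'}$. There are at most $C_nK$ pairs $(e,z_1)$, so
\begin{equation}\label{eq:crossed}
\nu(\text{crossed frames})\le C_nK(1+\delta)^{-\kappa}\,\nu(\cT_{L'}).
\end{equation}

\emph{Step 4: uncrossed tubes.} Let $Y$ be the set of uncrossed frames in $\cT_L$, and let $s=\beta/(4\kappa L')$. Assume $L$ is so large that $L'\ge1$ and $s\le1/(4q)$. Let $\cT'$ be the set of frames whose dilation by the scalar $1-1/\kappa$ lies in $\cT_{L'}$. Then
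\[
\nu(\cT')=(1-1/\kappa)^{-d(\kappa+n)}\nu(\cT_{L'})\le C_n\nu(\cT_{L'}).
\]
For $|\eta|\le s$ we have $L'|\eta|\le1/\kappa$, so $S_\eta Y\subset\cT'$. For any frame $f$, the set of $|\eta|\le s$ with $S_{-\eta}f\in Y$ has diameter at most $1/L$, by the definition of $Y$. Thus \eqref{eq:shear} and Fubini's theorem give
\[
\tfrac12|B|\,s^d\,\nu(Y)\le\int_{|\eta|\le s}\nu(S_\eta Y)\,d\eta\le|B|\,L^{-d}\,\nu(\cT').
\]
That is,
\begin{equation}\label{eq:uncrossed}
\nu(Y)\le C_n(\kappa/K)^d\,\nu(\cT_{L'}).
\end{equation}

\emph{Step 5: conclusion.} The constants $C_n$ above do not depend on $K$ or $\kappa$. Take $\kappa=\lceil(d+1)\log K/\log(1+\delta)\rceil$ and then $K=K(n)$ large. Adding \eqref{eq:crossed} and \eqref{eq:uncrossed} yields $\nu(\cT_L)\le K^{1/2-d}\nu(\cT_{L/K})$ for $L\ge L_0(n)$. By iteration, $\nu(\cT_L)\le CL^{1/2-d}$ for $L\ge1$.

Let $(x,\theta)$ be the midpoint vector of an $\ep$-free segment of length $6L$. Consider the frames at $x$ with $v=r\theta$, $2\le r\le3$, and with $2A/\ep$ within $\frac14$ of an isometry onto $\theta^\perp$. They lie in $\cT_L$ and satisfy $\dist(v,A\RR^d)\ge1$. Hence $\nu(\cT_L)\ge c\,\ep^{d(\kappa+n)}|E(\ep,6L)|$. This proves the claim for lengths at least $6$, and for smaller lengths it is trivial.
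\end{proof}

\section{Quantitative estimates on free trajectories}\label{sec:quant}

\subsection{Periodicity}

\begin{theorem}\label{thm:dyn}
There is an integer $k=k(\ep)\le C\ep^{-N}$ such that, if $w_1\dots w_m$ is the word of an $\ep$-free segment and $m\ge5k$, then $w_k\dots w_{m-k}$ has a period less than $k$. Moreover,
\begin{equation}\label{eq:vol}
|E(\ep,L)|\le C\ep^{-N}L^{-d}\qquad\text{for all }L>0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $p(m)$ be the number of $m$-letter words of $\ep$-free segments, where $m\ge C/\ep$. Realise such a word by a segment running from its first to its last crossing, and prolong it by $c_0\ep/2$ at both ends. The length is now between $c_0\ep m$ and $m$. Move the initial point by at most $c\ep^2$ and the direction by at most $c\ep^2/m$. For small $c$, Lemma \ref{lem:basic}(a),(b) shows that throughout this motion the crossings stay transversal and the endpoints stay off $\pa P$. So the word is unchanged, and the segment remains $\ep/4$-free. Different words thus give disjoint subsets of $E(\ep/4,c_0\ep m)$, each of measure at least $c\ep^{2n+2d}m^{-d}$. Proposition \ref{prop:vol} gives
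\[
p(m)\le C\ep^{-N}m^{1/2}.
\]
We can therefore fix $k\le C\ep^{-N}$ with $k\ge C/\ep$ and $p(4k)<k$.

Let $0\le i\le m-5k$. Two of the $k$ blocks of length $4k$ starting at $i+1,\dots,i+k$ coincide. So $w$ has a period $q_i<k$ on the index interval $[i+k,i+4k]$. We may choose $q=q_0$ as a function of $w_1\dots w_{5k}$. Suppose that $w$ has period $q$ on $[k,j-1]$, where $j=i+4k$ and $i\ge1$. Then
\begin{equation}\label{eq:FW}
w_j=w_{j-q_i}=w_{j-q_i-q}=w_{j-q}.
\end{equation}
By induction $w$ has period $q$ on $[k,m-k]$. In particular, the first $5k$ letters determine all the others except the last $k$.

Now let $L\ge10k$, and take two vectors in $E(\ep,L)$, based off $\pa P$, whose words share their first $5k$ letters. If $m$ is the length of the shorter word, they share $m-k$ letters. The two trajectories then unfold to straight segments from $\overline P$ to the same reflected copy of $\overline P$, and one of these segments has length at least $L-k-1\ge L/2$. So their initial directions in $P$ differ by at most $C/L$. Hence $|E(\ep,L)|\le Cp(5k)L^{-d}$. For $L<10k$ we use $|E(\ep,L)|\le C\le Ck^dL^{-d}$.
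\end{proof}

In particular, complete $\ep$-free trajectories have fewer than $k$ different words, each of period less than $k$. For convex $P$, this bounds both the number and the lengths of the periodic tubes of \cite{CGM} by $C\ep^{-N}$.

\subsection{Recurrence}

\begin{lemma}\label{lem:rec}
Suppose that $Q\ge1$ and $|E(\ep/2,L)|\le QL^{-d}$ for all $L>0$. If $\gamma:I\to M$ is an $\ep$-free segment and $t_0\in I$, then
\[
|\{t\in I:\dist(\gamma(t),\gamma(t_0))<\ep\}|\ge c\,\ep^{n+d}Q^{-1}|I| .
\]
\end{lemma}

\begin{proof}
Keeping the longer side of $t_0$, we may assume $I=[0,\ell]$ and $t_0=0$. The case $\ell\le\ep$ is trivial. For $t\in[0,\ell/2]$, let $D_t$ be the set of unit vectors based within $c_0\ep/8$ of $\gamma(t)$, with direction within $c_0\ep/(8\ell)$ of $\dot\gamma(t)$. The geodesic of such a vector is, at time $s$, within $\ep/4$ of $\gamma(t+s)$ whenever $t+s\in I$. Thus $D_t\subset E(\ep/2,\ell/2)$, and $|D_t|\ge c\ep^{n+d}\ell^{-d}$ by Lemma \ref{lem:basic}(a).

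By Fubini's theorem, some vector lies in $D_t$ for all $t$ in a set $J$ of measure at least $c\ep^{n+d}\ell/Q$. Let $t\le t'$ belong to $J$. Following that vector backwards for time $t$ shows that $\dist(\gamma(0),\gamma(t'-t))\le\ep/2$. Now fix $t\in J$ with at least half of $J$ to its right, and let $t'$ vary.
\end{proof}

\subsection{Unfolding the free region}
Let $\cO=\cO(\ep,\ell)$ with $\ell\ge20k(\ep)$. A \emph{chain} from $f$ is a sequence $f_0=f$, $f_i=f_{i-1}\cdot b_i$, such that $f_{i-1}\cdot tb_i\in\cO$ for $0\le t\le1$. Its \emph{displacement} is $\sum b_i$. The displacements of chains from $f$ form an open set $R_f\subset\RR^n$ containing $0$. Reflected copies of a non-convex polyhedron may overlap, so the following needs proof.

\begin{lemma}\label{lem:unfold}
The endpoint $\Phi_f(b)$ of a chain from $f$ depends only on its displacement $b$. Any two points $(y,z),(y',z')\in R_f$ satisfy
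\begin{equation}\label{eq:thin}
|y-y'|\le1+4|z-z'|/\ell .
\end{equation}
For fixed $b$, the map $f\mapsto\Phi_f(b)$ is injective and measure preserving on its domain.
\end{lemma}

\begin{proof}
For $f\in\cO$, let $\dots<z_0\le0<z_1<\dots$ be the crossing times of $z\mapsto f\cdot ze_n$ in $|z|\le\ell/2$, with letters $w_j$. Near $(z_j,z_{j+1})e_n$ the map $b\mapsto\pi(f\cdot b)$ is the inverse of a Euclidean isometry $g_j$, and $g_j=g_{j-1}\sigma_{w_j}$. Since $f$ is oriented, $g_0$ determines $f$. By Theorem \ref{thm:dyn}, the letters extend to a bi-infinite word of period less than $k$. This defines $g_j=g_j^f$ for all $j\in\ZZ$. Let $\Pi_j$ be the mirror of the reflection $g_jg_{j-1}^{-1}$.

As in \eqref{eq:FW}, two words with periods less than $k$ which agree in $2k$ consecutive places agree everywhere. So the extension is unique. Also, a small translation of $f$ preserves the crossings with $|z_j|\le\ell/4$, so it only translates the sequence $(g_j)$ and shifts its index by at most one. Following a chain from $f$ to $f'$ with displacement $b$ in small steps, we therefore obtain an index $j$ such that
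\[
g_i^{f'}(\cdot)=g^f_{i+j}(\cdot)-b\qquad\text{for all }i .
\]
Call the pairs $(b,j)$ obtained in this way \emph{admissible}. Their indices form an interval of $\ZZ$. For each admissible pair there is $j^+>j$ with the following properties.
\begin{itemize}
\item[(i)] The segment $b+[0,\ell/2]e_n$ starts in $g_j\overline P$, meets $g_i\overline P$ for $j\le i\le j^+$, and ends in $g_{j^+}\overline P$.
\item[(ii)] The line $b+\RR e_n$ crosses $\Pi_j$ transversally at or below $b$, and crosses $\Pi_{j+1},\dots,\Pi_{j^+}$ transversally strictly above $b$.
\end{itemize}

Let $(b,j)$ and $(b',j')$ be admissible, with $j\le j'$. Put $(b_0,j_0)=(b,j)$. As long as $j_s^+\le j'$, choose an admissible pair $(b_{s+1},j_{s+1})$ with $j_{s+1}=j_s^+$. This stops at some $s$ with $j_s\le j'<j_s^+$. By (i) and $\diam P=1$,
\[
|b'-b-(s\ell/2+t)e_n|\le s+1\qquad\text{for some }t\in[0,\ell/2].
\]
Hence $|y-y'|\le s+1$ and $|z-z'|\ge s\ell/4$, which gives \eqref{eq:thin}. If $b=b'$, then $s=0$, so $j'<j^+$. Property (ii), applied to both pairs, then forces $j'=j$. The two endpoints have the same $g_0$ and so coincide.

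Finally, reversing a chain gives $f=\Phi_{\Phi_f(b)}(-b)$. So $f\mapsto\Phi_f(b)$ is injective. Locally it is a fixed composition of translations, so it preserves measure.
\end{proof}

\subsection{A sharper bound for polygons}

\begin{prop}\label{prop:plane}
If $n=2$, then $|E(\ep,L)|\le C\log(1/\ep)/(\ep L)$ for all $L>0$.
\end{prop}

\begin{proof}
Identify $\cF$ with the unit tangent bundle by $f\mapsto fe_2$. Let $\cK=\cO(\ep/2,L/2)$, so that $|E(\ep,L)|\le|\cK|$, and let $h$ be the $(\ep/6,L/6)$-smoothing of $\cK$. Then $h$ vanishes over $U_{\ep/3}$ and $\int h=|\cK|$. By \eqref{eq:smooth}, $\|X_1h\|\,\|X_2h\|\le C|\cK|/(\ep L)$, where all norms are in $L^2$.

Let $h=\sum h_j$ be the Fourier expansion in the angle $\theta$. In Euclidean charts the operators $\eta_\pm=\frac12(X_2\pm iX_1)$ equal $\frac12e^{\pm i\theta}(\pa_1\mp i\pa_2)$, so they shift the modes by $\pm1$. They commute and $\eta_+^*=-\eta_-$. Since $h_j$ has compact support, $\|\eta_+h_j\|=\|\eta_-h_j\|$. Moreover,
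\[
(X_2h)_{j+1}=\eta_+h_j+\eta_-h_{j+2},\qquad i(X_1h)_{j+1}=\eta_+h_j-\eta_-h_{j+2}.
\]
Therefore $\|\eta_+h_j\|^2-\|\eta_+h_{j+2}\|^2\le\|(X_1h)_{j+1}\|\,\|(X_2h)_{j+1}\|$. Summing over $j=0,2,4,\dots$ gives
\[
\|\nabla h_0\|^2\le C\|X_1h\|\,\|X_2h\|\le C|\cK|/(\ep L).
\]
In a fixed sector at a vertex, $h_0$ vanishes for $r<\ep/3$. For larger $r$, the Cauchy--Schwarz inequality on each radius gives $|h_0(r)|^2\le\log(3r/\ep)\int|\pa_sh_0|^2s\,ds$. Together with the Poincar\'e inequality on each copy of $P$, this yields $\|h_0\|^2\le C\log(1/\ep)\|\nabla h_0\|^2$. Since $|\cK|^2\le C\|h_0\|^2$, the claim follows.
\end{proof}

\section{A control estimate for wave packets}\label{sec:control}

Let $u(t)=e^{it\Delta}u_0$, where $u_0$ is a finite sum of eigenfunctions. We extend it to $M$ and normalise so that $\|u(t)\|_{L^2(M)}=1$.

\subsection{The wave packet transform}
Let $g$ be a real radial bump function supported in $|b|<\ep$, with $\|g\|_{L^2}=1$ and $\|\nabla^mg\|_{L^2}\le C_m\ep^{-m}$. For $f\in\cF$ with $\rho(f)>\ep$, and for $\omega>0$, put
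\[
W(t,f,\omega)=(2\pi)^{-n/2}\int u(t,f\cdot b)\,e^{-i\omega z}g(b)\,db .
\]
Let $Y_j=X_j$ for $j<n$ and $Y_n=X_n-i\omega$. Applying $Y_j$ to $W$ replaces $g$ by $-\pa_jg$. Let $a_m$ be the Euclidean norm of the tensor $(Y_{j_1}\cdots Y_{j_m}W)$. As $g$ is radial, $W$ and $a_m$ depend only on $t$ and $\zeta=(x,\xi)\in TM$, where $\xi=\omega fe_n$. We normalise $df\,\omega^{n-1}d\omega$ so that it projects to $dx\,d\xi$.

Plancherel's theorem gives $\int a_m^2\,d\xi=\int|u(t,f\cdot b)|^2|\nabla^mg(b)|^2\,db$. Since translations preserve measure, for every $t$ and $r$ we obtain
\begin{equation}\label{eq:planch}
\|a_m\|_{L^2(\ep<\rho<r)}\le C_m\ep^{-m}\|u\|_{L^2(U_{r+\ep})},\qquad \|u\|_{L^2(\rho>3\ep)}\le\|a_0\|_{L^2(\rho>2\ep)} .
\end{equation}
The Schr\"odinger equation becomes
\begin{equation}\label{eq:W}
\Big(i\pa_t+\sum X_j^2\Big)W=0,\quad\text{equivalently}\quad(\pa_t+2\omega X_n-i\omega^2)W=i\sum Y_j^2W .
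\end{equation}
Let $\varphi_s$ be the geodesic flow on $TM$ with velocity $2\xi$. The $Y_j$ commute with \eqref{eq:W}, so for almost every $s$,
\begin{equation}\label{eq:transport}
\Big|\frac{d}{ds}a_m(t+s,\varphi_s\zeta)\Big|\le C_n\,a_{m+2}(t+s,\varphi_s\zeta).
\end{equation}
Finally, $W$ is obtained from the transform of $(1-\Delta)^{-1}u$ by applying $1+\omega^2-2i\omega Y_n-\sum Y_j^2$. Hence
\begin{equation}\label{eq:low}
\|a_0(t)\|_{L^2(\omega\le\Lambda)}\le C\Lambda^2\|(1-\Delta)^{-1}u_0\|\qquad\text{for }\Lambda\ge1/\ep .
\end{equation}

\subsection{Packets that approach the singular set}
Put $\tau=\ep^3$. Let $\cC$ be the set of $\zeta$ with $\rho>2\ep$ and $\xi\ne0$ whose orbit $\varphi_s\zeta$ reaches $\{\rho\le6\ep\}$ at some time $|s|\le\tau$. Let $\vartheta$ be the proportion of time given by Lemma \ref{lem:rec} for $2\ep$-free segments. By \eqref{eq:vol} and Proposition \ref{prop:plane}, we may take
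\begin{equation}\label{eq:theta}
\vartheta=c\ep^N\ \text{ in general},\qquad\vartheta=c\ep^4/\log(1/\ep)\ \text{ if }n=2 .
\end{equation}
Write $\mathcal N=\|u\|_{L^2((-\tau,2T+\tau)\times U_{9\ep})}$.

\begin{lemma}\label{lem:class}
For $m\in\{0,1\}$ and every integer $J\ge1$,
\[
\|a_m\|_{L^2((0,2T)\times\cC)}\le C_J\,\ep^{-m}\big(\vartheta^{-1/2}\mathcal N+\ep^J\big).
\]
\end{lemma}

\begin{proof}
If $\rho(\zeta)\ge2\ep$, let $I(\zeta)$ be the component of $0$ in $\{|s|\le\tau:\rho(\varphi_s\zeta)\ge2\ep\}$. For $s\in I(\zeta)$ we have $-s\in I(\varphi_s\zeta)$ and $|I(\varphi_s\zeta)|\le2|I(\zeta)|$. Invariance of $dx\,d\xi$ therefore gives, for any $H\ge0$,
\begin{equation}\label{eq:average}
\int_{\cC}\frac1{|I(\zeta)|}\int_{I(\zeta)}H(\varphi_s\zeta)\,ds\,d\zeta\le2\int_{\rho\ge2\ep}H\,d\zeta .
\end{equation}

Fix $t$ and $\zeta\in\cC$, and write $I=I(\zeta)$ and $h_j(s)=a_j(t+s,\varphi_s\zeta)$. At some time in $I$ we have $\rho\le6\ep$. By Lemma \ref{lem:rec}, $\rho<8\ep$ on a proportion at least $\vartheta$ of $I$. Thus
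\[
\inf_Ih_j\le o_j:=\Big(\frac1{\vartheta|I|}\int_I\mathbf 1_{\{\rho<8\ep\}}h_j^2\,ds\Big)^{1/2}.
\]
By \eqref{eq:transport}, $\sup_Ih_j\le o_j+C\int_Ih_{j+2}$. Iterating this $J$ times,
\[
a_m(t,\zeta)\le C_J\sum_{j<J}\tau^jo_{m+2j}+C_J\tau^J\Big(\frac1{|I|}\int_Ih_{m+2J}^2\,ds\Big)^{1/2}.
\]
Take $L^2$ norms in $(t,\zeta)$, and use \eqref{eq:average}, \eqref{eq:planch} and $\tau\ep^{-2}=\ep$.
\end{proof}

\subsection{The remaining packets}
For each $\omega$ put $\ell=\omega\tau/2$. The complement of $\cC$ in $\{\rho>2\ep\}$ then corresponds to the frames in $\cO(6\ep,4\ell)$. Set
\[
\Lambda=2\tau^{-1}\max\big(20k(3\ep),\,\ep^{-2d-2}\big)\le C\ep^{-N}.
\]

\begin{prop}\label{prop:trapped}
For every $t_0\in[0,T]$,
\[
\|a_0(t_0)\|_{L^2(\{\rho>2\ep,\ \omega\ge\Lambda\}\setminus\cC)}\le C\ep^{-2d-3}\vartheta^{-1/2}\mathcal N+C\ep .
\]
\end{prop}

\begin{proof}
Fix $\omega\ge\Lambda$. Let $\chi$ be the $(\ep,\ell)$-smoothing of $\cO(5\ep,3\ell)$. It equals $1$ on $\cO(6\ep,4\ell)$ and vanishes outside $\cO(4\ep,2\ell)$, and its derivatives vanish outside $\cC$. Put $V=\chi W$. By \eqref{eq:W},
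\[
F:=\Big(i\pa_t+\sum X_j^2\Big)V=\sum(X_j^2\chi)W+2\sum(X_j\chi)Y_jW+2i\omega(X_n\chi)W .
\]
Since $\omega/\ell=2\ep^{-3}$, \eqref{eq:smooth} gives $|F|\le C\ep^{-3}\mathbf 1_{\cC}(a_0+\ep a_1)$.

We apply Lemma \ref{lem:unfold} to $\cO=\cO(3\ep,\ell)$. Let $D=\{|y|\le\ep,\ |z|\le\ell\}$, and note that
\begin{equation}\label{eq:margin}
\cO(4\ep,2\ell)\cdot b\subset\cO\qquad\text{for }b\in D .
\end{equation}
Hence, for $f\in\cO$, the function $V\circ\Phi_f$ extends by zero from $R_f$ to a smooth function on $\RR^n$, and $\pa_j$ corresponds to $X_j$. Take $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and define
\[
v_f(t,b)=\phi\Big(\frac{z-2\omega t}{\ell}\Big)V\big(t_0+t,\Phi_f(b)\big),\qquad0\le t\le T .
\]
Then $(i\pa_t+\Delta)v_f=\phi F+2\ell^{-1}\phi'\,Y_nV+\ell^{-2}\phi''V$. Its modulus is at most $C\,G(t_0+t,\Phi_f(b))$, where
\[
G=\ep^{-3}\mathbf 1_{\cC}(a_0+\ep a_1)+\ell^{-1}(a_0+a_1).
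\]

By \eqref{eq:thin}, the support of $v_f(t)$ has diameter at most $17$ in the $y$ variable. Since $0\in R_f$, it also lies in
\[
\Sigma_t=\{|z-2\omega t|\le2\ell,\ |y|\le C/\tau\},
\]
which does not depend on $f$. Lemma \ref{lem:up} gives
\[
\int_{D\cap R_f}|V(t_0,\Phi_f(b))|^2\,db\le C\int_0^T\!\!\int_{\Sigma_t\cap R_f}G(t_0+t,\Phi_f(b))^2\,db\,dt .
\]
Integrate over $f\in\cO$. For fixed $b$, the map $f\mapsto\Phi_f(b)$ is injective and measure preserving. If $b\in D$, its image contains $\cO(4\ep,2\ell)$ by \eqref{eq:margin}. As $|\Sigma_t|/|D|\le C(\ep\tau)^{-d}$, we obtain
\[
\|V(t_0)\|^2_{L^2(\cF)}\le C\ep^{-4d}\int_0^{2T}\|G(t)\|^2_{L^2(\cO)}\,dt .
\]
Now integrate over $\omega\ge\Lambda$. Bound the first term of $G$ by Lemma \ref{lem:class} with $J=2d+4$, and the second by \eqref{eq:planch} and $\ell\ge\ep^{-2d-2}$. Since $|V|=a_0$ on $\cO(6\ep,4\ell)$, this proves the claim.
\end{proof}

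\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Let $u$ be as in Section \ref{sec:control}. By \eqref{eq:planch},
\begin{equation}\label{eq:split}
1\le\|u(t)\|_{L^2(U_{9\ep})}+\|a_0(t)\|_{L^2(\rho>2\ep)} .
\end{equation}
Split $\{\rho>2\ep\}$ into $\cC$, the part with $\omega\le\Lambda$, and the rest. Take $L^2$ norms over $t\in(0,T)$, and apply Lemma \ref{lem:class}, \eqref{eq:low} and Proposition \ref{prop:trapped} respectively. With \eqref{eq:theta}, this gives
\[
1\le C\ep^{-N}\big(\mathcal N+\|(1-\Delta)^{-1}u_0\|\big)+C\ep .
\]
For $\ep\le c$ the last term is absorbed and $\tau\le T$. After a time translation, and with $(9\ep,4T)$ renamed $(\ep,T)$, this is \eqref{eq:weak}. It extends to all of $L^2(P)$ by density.

For \eqref{eq:obs} we use the compactness--uniqueness argument of \cite{BLR}. Let $\mathcal I_t$ be the space of data whose solution vanishes on $(0,t)\times U_\ep$. The operator $(1-\Delta)^{-1}$ is compact, by Rellich's theorem on each simplex. So \eqref{eq:weak} shows that each $\mathcal I_t$ is finite dimensional. It also shows, by taking a weak limit, that $\mathcal I_T\ne0$ if \eqref{eq:obs} fails.

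The spaces $\mathcal I_t$ decrease with $t$, so $\mathcal I_{t_1}=\mathcal I_{t_2}$ for some $0<t_1<t_2\le T$. This space is invariant under $e^{is\Delta}$ for $0\le s\le t_2-t_1$, hence for all $s$. If it were nonzero, it would contain an eigenfunction vanishing on $U_\ep$. That is impossible, because eigenfunctions are analytic and $P$ is connected. Hence $\mathcal I_T=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For an eigenfunction, \eqref{eq:weak} with $T=1$ reads
\[
1\le C\ep^{-N}\big(\|u\|_{L^2(U_\ep)}+(1+\lambda)^{-1}\big).
\]
This gives \eqref{eq:high} after enlarging $C$ and $N$. In the remaining range $\lambda\le C\ep^{-N}$, the bound \eqref{eq:all} follows from Lemma \ref{lem:ucp}.
\end{proof}

\subsection{The sharp exponent for polygons}
Here we replace Proposition \ref{prop:trapped} by separation of variables on cylinders, as in \cite{BZ,HHM}, keeping track of all constants. We need the following fact: if $h''=sh$ on $[0,r]$, with $s\in\RR$ and $r\ge2\ep$, then
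\begin{equation}\label{eq:ode}
\int_0^r|h|^2\le C\Big(\frac r\ep\Big)^3\Big(\int_0^\ep|h|^2+\int_{r-\ep}^r|h|^2\Big).
\end{equation}
To prove it, scale to $\ep=1$ and take $h$ real. If $s\ge0$, then $h^2$ is convex, so on $[1,r-1]$ it is bounded by the bracket. If $s=-\mu^2$ with $\mu\ge1$, then $\sup h^2\le C\int_0^1h^2$. If $0<\mu<1$, write $h=A\cos\mu y+B\mu^{-1}\sin\mu y$. Then $A^2+B^2\le C\int_0^1h^2$ uniformly in $\mu$, and $|h|\le|A|+|B|r$.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
\emph{Step 1: cylinders.} Fix a small $\ep$. Let $\Gamma$ be the compact set of unit vectors whose complete geodesic is $6\ep$-free. These geodesics are closed \cite{GKT}. Indeed, by Theorem \ref{thm:dyn} the word has an even period. The corresponding orientation preserving isometry moves $P$ to infinity along the unfolded line, so it is a translation along that line.

Each such geodesic lies in a maximal immersed oriented cylinder $Z=(0,r_Z)\times\RR/\ell_Z\ZZ$, with $\ell_Z$ minimal. By maximality, each boundary circle contains a point at which $\rho$ tends to $0$. Near a vertex $\rho$ is the intrinsic distance to it, so $\rho\ge\min(y,r_Z-y,c)$ on $Z$. Vectors of $\Gamma$ have $6\ep\le y\le r_Z-6\ep$. By Lemma \ref{lem:basic}, $r_Z\le2$ and $\ell_Z\ge c\ep$.

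Lift the cylinders to the unit tangent bundle by their direction $e_2$. By maximality, distinct cylinders have disjoint lifts. Each lift is injective: a coincidence at different values of $y$ would extend the immersion periodically to the whole plane, contradicting Lemma \ref{lem:basic}(c).

Take finitely many cylinders with $r_Z\ge r$. The vectors based within $r/6$ of their central lines, and at an angle at most $r/(6L)$ to $e_2$, lie in $E(cr,L)$. For large $L$ these sets are embedded and disjoint. Proposition \ref{prop:plane} gives $\sum_{r_Z\ge r}\ell_Z\le Cr^{-3}\log(4/r)$. So $\Gamma$ involves only finitely many cylinders, and each of them satisfies
\begin{equation}\label{eq:cyl}
r_Z^3\,\ell_Z\le C\log(1/\ep).
\end{equation}

\emph{Step 2: localisation.} Let $\widehat Z$ be the set of $(x,\xi)$ over $Z$ with
\[
2\ep\le y\le r_Z-2\ep,\qquad\angle(\xi,e_2)\le\alpha,\qquad|\xi|\ge\Lambda .
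\]
Let $\widehat Z'$ be the subset where $3\ep\le y\le r_Z-3\ep$. Choose $\alpha=\alpha(\ep)\le1$ so small that the sets $\widehat Z$ embed disjointly in $TM$ and $2\alpha\ell_Z\le\ep$. The closures of $\cO(6\ep,L)$ are compact and decrease to a subset of $\Gamma$ as $L\to\infty$. So for all large $\Lambda$, the sets $\widehat Z'$ cover $\{\rho>2\ep,\ |\xi|\ge\Lambda\}\setminus\cC$.

\emph{Step 3: the estimate on a cylinder.} Let $u_0$ be an eigenfunction with eigenvalue $\lambda$, so that the $a_m$ do not depend on $t$. For fixed $\xi$, \eqref{eq:W} says that $(\Delta+\lambda)W(\cdot,\xi)=0$ on the part $2\ep<y<r_Z-2\ep$ of $Z$. Expand in a Fourier series in $z$ and apply \eqref{eq:ode} to each coefficient. This gives
\[
\int_{\widehat Z'}a_0^2\le C(r_Z/\ep)^3\int_{\widehat Z''}a_0^2,
\]
where $\widehat Z''\subset\widehat Z'$ is the subset on which $\min(y,r_Z-y)\le4\ep$.

Follow a point of $\widehat Z''$ under $\varphi_s$ for $0\le s\le\ell_Z/|\xi|$. It travels a distance $2\ell_Z$, stays in $\widehat Z$, and passes through $\{\rho\le5\ep\}$. So it spends a proportion at least $c\ep/\ell_Z$ of this time in $\{\rho<8\ep\}$. Averaging over those times and using \eqref{eq:transport} and \eqref{eq:planch},
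\[
\int_{\widehat Z''}a_0^2\le C\frac{\ell_Z}{\ep}\int_{\widehat Z\cap\{\rho<8\ep\}}a_0^2+C\ell_Z^2\Lambda^{-2}\ep^{-4}.
\]
Sum over $Z$, using the disjointness of the $\widehat Z$, \eqref{eq:cyl} and \eqref{eq:planch}:
\[
\sum_Z\int_{\widehat Z'}a_0^2\le C\ep^{-4}\log(1/\ep)\,\|u_0\|_{L^2(U_{9\ep})}^2+C(\ep)\Lambda^{-2}.
\]

\emph{Step 4: conclusion.} Insert this in \eqref{eq:split}, together with \eqref{eq:low} and Lemma \ref{lem:class} with $J=1$ and the planar value of $\vartheta$ from \eqref{eq:theta}. We get
\[
1\le C\ep^{-4}\log(1/\ep)\,\|u_0\|^2_{L^2(U_{9\ep})}+C\ep^2+C(\ep)\Lambda^{-2}+C\Lambda^4(1+\lambda)^{-2}.
\]
Let $\lambda\to\infty$, then $\Lambda\to\infty$, and absorb the term $C\ep^2$.
\end{proof}

\appendix
\section{A low energy estimate}\label{app}

The following is a standard propagation of smallness argument. We include it to check that the exponent depends only on $n$.

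\begin{lemma}\label{lem:ucp}
If $-\Delta u=\lambda u$ and $\|u\|_{L^2}=1$, then $\|u\|_{L^2(U_\ep)}\ge\exp\big(-C\ep^{-N}(1+\sqrt\lambda)\big)$.
\end{lemma}

\begin{proof}
We may assume $\mu:=\|u\|_{L^2(U_\ep)}\le\frac12$. Then there is $x\in M$ with $\rho(x)\ge\ep$ and $|u(x)|\ge c$. Let $B(0,R)\subset T_xM$ be the largest open ball on which $\exp_x$ is defined and $\rho\circ\exp_x>\ep/2$. Then $\ep/2\le R\le1$ by Lemma \ref{lem:basic}(c), and $\rho(\exp_xp)=\ep/2$ for some $p$ with $|p|=R$.

The function $h(b,s)=e^{\sqrt\lambda s}u(\exp_xb)$ is harmonic. Use its mean value property on balls of radius $c_0\ep/4$, and Lemma \ref{lem:basic}(a). On the ball of radius $R$ in $\RR^{n+1}$ this gives $|h|\le A:=C\ep^{-n/2}e^{2\sqrt\lambda}$. On the part of that ball within $\ep/4$ of $(p,0)$, it gives $|h|\le A\mu$.

Place balls $B_j$ with centres on the radius from $(p,0)$ to the origin, at distance $r_j=\min\big(R,(17/16)^j\ep/8\big)$ from $(p,0)$, and with radius $r_j/8$. Then $B_{j+1}\subset2B_j$, each $4B_j$ lies in the ball of radius $R$, and the origin is reached after at most $C_n\log(1/\ep)$ steps. The classical three-ball inequality for harmonic functions states that
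\[
\sup_{2B}|h|\le C_n\big(\sup_B|h|\big)^\sigma\big(\sup_{4B}|h|\big)^{1-\sigma},\qquad\sigma=\sigma(n)\in(0,1).
\]
Iterating it gives $c\le|h(0)|\le CA\mu^{\theta}$ with $\theta\ge\ep^{N}$. This implies the claim.
\end{proof}

\end{document}
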